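\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Approximation by algebraic hypersurfaces]{A negative answer to Schmidt's question on approximation by algebraic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $N=\binom{n+d}{d}$. Schmidt's extension of Wirsing's conjecture to several variables predicts that every point of $\R^n$ can be approximated with exponent $N$ by hypersurfaces of degree at most $d$ defined over $\mathbb{Q}$. We disprove this for every $d\ge2$ and all large $n$. There is a point $\xi$ with algebraically independent coordinates such that
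$$
\dist(\xi,\{P=0\})\gg H(P)^{-(1-c)N}
$$
for all nonzero integer polynomials $P$ of degree at most $d$, where $c>0$ depends only on $d$. The prediction for $\C^n$ fails in the same way.
\end{abstract}

\maketitle

\section{Introduction}

The box principle provides integer polynomials that are small at a given point. It is much harder to find integer polynomials that vanish near the point. In one variable this is the problem of Wirsing~\cite{Wi61}. The conjecture is that for every transcendental $\xi\in\R$ the inequality $|\xi-\alpha|\le H(\alpha)^{-d-1+\varepsilon}$ has infinitely many solutions in algebraic numbers $\alpha$ of degree at most $d$.

Schmidt~\cite{Sch07} posed the problem in several variables; see also the account in~\cite[Section~3.5]{Wa09}. Let $\mathcal{M}$ be a finite set of monomials in $n$ variables, and let $\xi\in\R^n$. He asked whether infinitely many integer linear combinations $P$ of these monomials satisfy
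\begin{equation}\label{question}
\dist(\xi,\{P=0\})\ll H(P)^{-|\mathcal{M}|}.
\end{equation}
For $\xi\in\C^n$ the expected exponent is $|\mathcal{M}|/2$. He obtained the expected exponent for sets of $n+1$ monomials and, in the real case, of $n+2$ monomials. The principal case is the set of all monomials of degree at most $d$. It corresponds to approximation by hypersurfaces of degree at most $d$, and for $n=1$ it is Wirsing's problem.

We show that the answer is negative in this principal case, over both $\R$ and $\C$, whenever $d\ge2$ and $n$ is large in terms of $d$. The exponent can fall short by a fixed proportion, so~\eqref{question} does not hold even asymptotically as $n\to\infty$. Our method needs many variables and does not decide Wirsing's original conjecture.

\bigskip

We mention some related results. For $n=1$ and $d=2$ the conjecture is a theorem of Davenport and Schmidt~\cite{DS67}. For $n=1$ and large $d$, Wirsing obtained an exponent of about $d/2$. This was raised to $d/\sqrt3$ by Badziahin and Schleischitz~\cite{BS21} and to $d/(2-\log2)$ by Po\"els~\cite{Po24}; see~\cite{Di26} for the $p$-adic case. Roy~\cite{Ro03} showed that the exponent expected for approximation by cubic algebraic \emph{integers} is not always attained. In several variables, the classifications of points by small values and by nearby zeros are compared in~\cite{Sch06}.

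In one variable it is known that a counterexample must give a singular point of the Veronese curve (see, e.g.,~\cite{BV20}), and the points constructed below are singular on a Veronese variety. The idea of obtaining singular points as limits of points on rational subspaces is due to Khintchine~\cite{Kh26}. It was extended to manifolds by Kleinbock, Moshchevitin and Weiss~\cite{KMW21}. Here we must also keep every rational hypersurface of degree at most $d$ away from the limit point, including those used to construct it.

\section{Main result}

Let $\K$ be $\R$ or $\C$, and put
\[
\sigma=[\K:\R],\qquad N=\binom{n+d}{d},\qquad M=\frac N\sigma .
\]
For any polynomial $f$, let $\|f\|$ be the largest absolute value of its coefficients. For an integer polynomial $P$ this is the height $H(P)$. Let $\mathcal{P}$ be the set of nonzero integer polynomials in $n$ variables of total degree at most $d$.

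We write $\dist(\xi,P)$ for the distance from $\xi$ to the set of \emph{complex} zeros of $P$. A lower bound for it is also a lower bound for the distance to the real zeros. Let $\omega_d(\xi)$ be the supremum of those $\omega$ for which $\dist(\xi,P)\le H(P)^{-\omega}$ holds for infinitely many $P\in\mathcal{P}$. A positive answer to Schmidt's question would give $\omega_d(\xi)\ge M$ for all $\xi\in\K^n$.

\begin{theorem}\label{main}
For every $d\ge2$ there are $c=c(d)>0$ and $n_0=n_0(d)$ with the following property. If $n\ge n_0$, then there is a point $\xi\in\K^n$ with algebraically independent coordinates such that
\begin{equation}\label{mainbound}
\dist(\xi,P)\gg H(P)^{-(1-c)M}\qquad\text{for all }P\in\mathcal{P}.
\end{equation}
In particular, $\omega_d(\xi)\le(1-c)M$. The set of such points has Hausdorff dimension at least $0.99\,\sigma n$.
\end{theorem}

The implied constant depends on $n$, $d$ and $\xi$. Our value of $c$ is very small, and we have not optimized it. The theorem is proved in Sections~\ref{secmain} and~\ref{seckey}. We first restate bounds like~\eqref{mainbound} in terms of gradients.

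\begin{proposition}\label{gradient}
Let $\omega>0$, and suppose that no $P\in\mathcal{P}$ vanishes at $\xi$. Then $\dist(\xi,P)\gg H(P)^{-\omega}$ for all $P\in\mathcal{P}$ if and only if
\begin{equation}\label{grad}
|\nabla P(\xi)|\ll H(P)^{\omega}|P(\xi)|\qquad\text{for all }P\in\mathcal{P}.
\end{equation}
\end{proposition}

\begin{proof}
Taking the logarithmic derivative of $P$ along a complex coordinate line through $\xi$ gives $|\partial_jP(\xi)|\le d\,|P(\xi)|/\dist(\xi,P)$. So the bound for the distance implies~\eqref{grad}. Conversely, applying~\eqref{grad} to the successive derivatives of $P$, we get
\begin{equation}\label{higher}
|\partial^eP(\xi)|\ll H(P)^{|e|\omega}|P(\xi)|
\end{equation}
for all multi-indices $e$. By Taylor's formula, $P$ has no zero within a small constant times $H(P)^{-\omega}$ of $\xi$.
\end{proof}

The next elementary observation shows that, for fixed $d$, no more than a constant factor can be lost.

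\begin{proposition}
For every $\xi\in\K^n$ we have $\omega_d(\xi)\ge M/d$.
\end{proposition}

\begin{proof}
We may assume that $\omega_d(\xi)<\infty$, so that no $P\in\mathcal{P}$ vanishes at $\xi$. Let $\omega>\max(\omega_d(\xi),0)$. By~\eqref{higher},
\[
H(P)\ll\max_{|e|\le d}|\partial^eP(\xi)|\ll H(P)^{d\omega}|P(\xi)|.
\]
The box principle gives infinitely many $P$ with $|P(\xi)|\ll H(P)^{1-M}$. Hence $d\omega\ge M$.
\end{proof}

The mechanism behind Theorem~\ref{main} can be seen in a single quadric.

\medskip
{\bf Example.} Let $\Lambda$ and $\bar\Lambda$ be conjugate linear forms over $\Z[\sqrt2]$ with $\|\Lambda\|\asymp\|\bar\Lambda\|\asymp H^{1/2}$. Then $Q=\Lambda\bar\Lambda$ is an integer polynomial of height $\asymp H$. Suppose that $\xi$ is at distance $H^{-0.8M}$ from $\{\Lambda=0\}$ and at distance $H^{-0.4M}$ from $\{\bar\Lambda=0\}$. Then
\[
|Q(\xi)|\asymp H^{1-1.2M},\qquad \dist(\xi,Q)=H^{-0.8M}.
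\]
So $Q$ is much smaller at $\xi$ than the box principle requires, while its zero set is much farther away than~\eqref{question} predicts. We shall construct a point that has $\gg n^2$ quadrics with this behaviour at every scale.

\section{Proof of Theorem~\ref{main}}\label{secmain}

From now on $n$ is large in terms of $d$, and $H$ runs through the positive integers. Implied constants and the meaning of ``large $H$'' may depend on $n$ and $d$. The latter may also depend on the point under consideration.

We use the following standard consequence of the Remez inequality in several variables~\cite{BG73}. For complex coefficients, apply that inequality to the real or the imaginary part.

\begin{lemma}\label{remez}
Let $I\subset\R^t$ be a cube, and let $f\ne0$ be a polynomial on $\R^t$ of degree at most $d$ with complex coefficients. Then for $0<\eta<1$,
\[
\Vol\{x\in I:|f(x)|\le\eta\|f\|\}\ll\eta^{1/d},
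\]
where the implied constant depends only on $d$, $t$ and $I$.
\end{lemma}

A small proportion of the coordinates of $\xi$ will be supplied by the next lemma, which is proved in Section~\ref{seckey}. The others will be chosen at random.

\begin{lemma}\label{key}
For every $d\ge2$ there is $b=b(d)>0$ with the following property. For all large $n$ there exist $s\le n/(100d^2)$ and a point $\zeta\in\R^s$ with algebraically independent coordinates such that, for all large $H$:
\begin{itemize}
\item[(a)] every integer polynomial $R$ in $s$ variables of degree at most $d$ and height at most $H$ satisfies $|\nabla R(\zeta)|\le H^{0.9M}|R(\zeta)|$;
\item[(b)] there are at least $bn^2$ linearly independent integer quadratic forms $Q$ in $s$ variables with $H(Q)\ll H^{0.98}$ and $|Q(\zeta)|\ll H^{-1.04M}$.
\end{itemize}
\end{lemma}

Put $r=n-s$, and let $I$ be the unit cube in $\K^r=\R^{\sigma r}$. We show that $\xi=(\zeta,u)$ satisfies~\eqref{mainbound} for almost all $u\in I$. This proves the theorem, because $r\ge0.99n$ and the coordinates of $(\zeta,u)$ are algebraically independent for almost all $u$.

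Write $P\in\mathcal{P}$ as $P(x,u)=\sum_eP_e(x)u^e$. Call $P$ \emph{full} if $P_e\ne0$ for some $e$ with $|e|=d$.

First consider the polynomials that are not full. They involve only
\[
N_0=N-\binom{r+d-1}{d}\le\frac{N}{50d}
\]
monomials, so $O(H^{N_0})$ of them have height at most $H$. Apply Lemma~\ref{remez} to each $P(\zeta,\cdot)$ with $\eta=H^{-d(N_0+2)}$. The exceptional sets have total measure $O(H^{-2})$, and $d(N_0+2)\le0.05M$. By the Borel--Cantelli lemma, for almost all $u$ and all large $H$, all these polynomials satisfy
\[
|P(\xi)|\ge H^{-0.05M}\max_e|P_e(\zeta)|.
\]
By Lemma~\ref{key}(a) we have $|\nabla P(\xi)|\ll H^{0.9M}\max_e|P_e(\zeta)|$. Therefore
\begin{equation}\label{notfull}
|\nabla P(\xi)|\ll H^{0.95M}|P(\xi)|.
\end{equation}

Now let $P$ be full, of height at most $2H$. Some derivative $f=\partial P/\partial u_j$ contains a monomial of degree $d-1$ in $u$, and then $\|f(\zeta,\cdot)\|\ge1$. There are $O(H^{N_1})$ possibilities for $f$, where $N_1=\binom{n+d-1}{d-1}$. Put $\gamma=d(N_1+2)$. The same argument shows that for almost all $u$ and all large $H$,
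\begin{equation}\label{bigder}
\max_j\left|\frac{\partial P}{\partial u_j}(\xi)\right|\ge H^{-\gamma}
\end{equation}
for all full $P$ of height at most $2H$. Note that $\gamma/N\to0$ as $n\to\infty$.

For $\eta>0$, let $\Psi(u)$ be the number of $P\in\mathcal{P}$ of height at most $2H$ that satisfy~\eqref{bigder} and $|P(\xi)|\le2\eta$. We bound its mean value by the usual argument for large derivatives (cf.~\cite{Be99}). Fix $P$, $j$ and all coordinates of $u$ except $u_j$. On the set where $|\partial P/\partial u_j|\ge H^{-\gamma}$, the map $u_j\mapsto P(\xi)\in\K$ is at most $d$-to-one and has Jacobian at least $H^{-\sigma\gamma}$ in absolute value. So the part of this set where $|P(\xi)|\le2\eta$ has measure $O((\eta H^\gamma)^\sigma)$. Summing over $P$ and $j$, we obtain
\begin{equation}\label{mean}
\int_I\Psi(u)\,du\ll H^{N+\sigma\gamma}\eta^\sigma .
\end{equation}

Next we show that one small full polynomial produces many. Consider the sums
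\[
P'=\sum_Q\sum_{|e|=d-2}a_{Q,e}\,Q(x)u^e,\qquad a_{Q,e}\in\Z\cap[0,H^{0.01}],
\]
where $Q$ runs through the forms of Lemma~\ref{key}(b). These sums are distinct, and there are at least
\[
H^{0.01bn^2\binom{r+d-3}{d-2}}\ge H^{c_1N}
\]
of them, for some $c_1=c_1(d)\in(0,0.1)$. None of them contains a monomial of degree $d$ in $u$. For large $H$ they satisfy $H(P')\le H$ and $|P'(\xi)|\le H^{-M}$.

Take $\eta=H^{-(1-c_1/2)M}$, and suppose that a full $P$ of height at most $H$ has $|P(\xi)|\le\eta$. Then every $P+P'$ is full, has height at most $2H$, and is at most $2\eta$ in absolute value at $\xi$. In view of~\eqref{bigder}, this gives $\Psi(u)\ge H^{c_1N}$. By~\eqref{mean}, the set of $u$ satisfying the last inequality has measure
\[
\ll H^{\sigma\gamma-c_1N/2}\le H^{-2},
\]
since $n$ is large. Hence, for almost all $u$ and all large $H$, every full $P$ of height at most $H$ has $|P(\xi)|>\eta$. As $|\nabla P(\xi)|\ll H$, it follows that
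\[
|\nabla P(\xi)|\ll H^{(1-c_1/2)M+1}|P(\xi)|.
\]
Together with~\eqref{notfull}, this gives~\eqref{grad} with $\omega=(1-c_1/3)M$. Proposition~\ref{gradient} completes the proof, with $c=c_1/3$.

\section{Proof of Lemma~\ref{key}}\label{seckey}

The point $\zeta$ will be obtained from an infinite product of linear substitutions over $\mathbb{Q}(\sqrt2)$. Each substitution makes a fixed proportion of the current coordinates very small. The substitutions are arranged so that the coordinates which are mixed together have nearly the same order of magnitude. This allows a coordinate to be used again after a bounded number of steps.

\medskip
{\bf Parameters.} Let $\OO=\Z[\sqrt2]$, and let a bar denote conjugation in $\mathbb{Q}(\sqrt2)$. Every point of $\R^2$ is within $2$, in each coordinate, of some $(a,\bar a)$ with $a\in\OO$. Put
\[
\theta=1.1,\qquad B=100d,\qquad B'=B-3-2d,\qquad E=\lfloor0.8BM\rfloor .
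\]
Then $E/B'\le0.83M$. Let $J$ and $L$ be the least integers with
\[
\theta^J\ge B^{2d},\qquad \theta^{J(L-1)}\ge E .
\]
Thus $J$ depends only on $d$, and $B^L\le B^2E^{1/(2d)}=o(n)$ as $n\to\infty$.

For $k\ge1$ put $q_k=2^{\lceil\theta^k\rceil}$. Then $q_j$ divides $q_k$ for $j\le k$, and for large $k$,
\begin{equation}\label{growth}
\prod_{j\le k}q_j\le q_k^{12},\qquad
\prod_{j\le k-J}q_j\le q_k^{1/B^3},\qquad
\prod_{j\le k-JL}q_j^E\le q_k^{1/B^3}.
\end{equation}
Choose $\kappa_k\in\OO$ with $(\kappa_k,\bar\kappa_k)$ within $2$ of $(q_k^{2E},q_k^E)$, and put $\delta_k=1/\kappa_k$. Then $\delta_k,\bar\delta_k\in(0,1)$ and
\[
\delta_k\asymp q_k^{-2E},\qquad\bar\delta_k\asymp q_k^{-E}.
\]

Let $\varepsilon=\varepsilon(d)\le1/(100d^2)$ be a small positive number. Put $\rho=\lfloor\varepsilon n/(2JB^L)\rfloor$ and
\[
\Omega=\{0,\dots,J-1\}\times\{1,\dots,\rho\}\times\{0,\dots,B-1\}^L,\qquad s=2|\Omega|.
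\]
Then $\varepsilon n/2\le s\le\varepsilon n$, and $N'=\binom{s+d}{d}\le2\varepsilon^dN$ for large $n$. We fix $\varepsilon$ so small that, for large $n$,
\begin{equation}\label{eps}
75Bd(N'+2)\le0.01M .
\end{equation}

The last $L$ entries $a_0,\dots,a_{L-1}$ of an index $i\in\Omega$ are called its \emph{digits}. Given $k\ge1$, write $k\equiv g+Jp\pmod{JL}$ with $0\le g<J$ and $0\le p<L$. A \emph{$k$-block} is a set of $B$ indices that have first entry $g$ and differ only in the digit $a_p$. We list its elements as $i_0,\dots,i_{B-1}$ according to the value of this digit, and call $i_0$ a \emph{$k$-head}. There are $m=|\Omega|/(JB)$ such blocks. Two properties follow from the definition:
\begin{itemize}
\item[(I)] the $j$-blocks, for any $J$ consecutive values of $j$, form a partition of $\Omega$;
\item[(II)] if $0<k-j<JL$, then a $k$-block consists entirely of $j$-heads or contains none.
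\end{itemize}

\medskip
{\bf The point.} We use independent random variables, uniformly distributed on $[1,2]^2$. There is one variable $\beta_i$ for each $i\in\Omega$ without zero digits, and one variable $\beta_{k,i}$ for each $k\ge1$ and each $k$-head $i$. Pairs are multiplied coordinatewise.

For $k\ge0$ define $U_{k,i}\in\R^2$ by induction on the number of zero digits of $i$. If there are none, let $U_{k,i}=\beta_i$. Otherwise let $j>k$ be least such that $i$ is a $j$-head, let $i=i_0,i_1,\dots$ be its $j$-block, and put
\[
U_{k,i}=\beta_{j,i}\,U_{j,i_1}.
\]
This is legitimate because $i_1$ has fewer zero digits than $i$. We regard $U_k=(U_{k,i})_{i\in\Omega}$ as a point of $\R^\Omega\times\R^\Omega$. Its coordinates lie in $[1,2^{L+1}]$. We have $U_{k-1,i}=\beta_{k,i}U_{k,i_1}$ if $i$ is a $k$-head, and $U_{k-1,i}=U_{k,i}$ otherwise.

For fixed $k$, each $U_{k,i}$ is the product of a variable attached to $i$, which we call its leading variable, and of variables attached to indices with fewer zero digits. Fix all the variables that are not leading. Then $U_k$ is an injective triangular function of the leading ones, with Jacobian at least $1$. No $\beta_{j,i}$ with $j\le k$ is leading. Hence
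\begin{equation}\label{density}
\text{given all $\beta_{j,i}$ with $j\le k$, the vector $U_k$ has density at most $1$.}
\end{equation}

By rounding, choose $\alpha_{k,i}\in q_k^{-1}\OO$ with $(\alpha_{k,i},\bar\alpha_{k,i})$ within $2/q_k$ of $\beta_{k,i}$. Since $q_k\ge4$, this number is nonzero. Define an $\Omega\times\Omega$ matrix $T_k$ as follows. Outside the $k$-blocks it is the identity. On each $k$-block, $z=T_kw$ means
\begin{align*}
z_{i_0}&=w_{i_0}+\alpha_{k,i_0}w_{i_1},\\
z_{i_l}&=w_{i_l}+q_k^{-1}w_{i_{l+1}}\qquad(1\le l\le B-2),\\
z_{i_{B-1}}&=w_{i_{B-1}}.
\end{align*}
In particular,
\begin{equation}\label{inverse}
w_{i_0}=z_{i_0}-\alpha_{k,i_0}\sum_{l=1}^{B-1}(-q_k)^{1-l}z_{i_l}.
\end{equation}
The entries of $T_k^{\pm1}$ and their conjugates are $O(1)$. The entries of $q_kT_k$ and $q_k^{B-1}T_k^{-1}$ lie in $\OO$. Let $D_k$ be the diagonal matrix with $\delta_k$ at the $k$-heads and $1$ elsewhere, and put
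\[
A_k=T_kD_k,\qquad G_k=A_1A_2\cdots A_k .
\]

A matrix $A$ over $\mathbb{Q}(\sqrt2)$ will always act on $\R^\Omega\times\R^\Omega$ by $A(z,z')=(Az,\bar Az')$. By construction, $A_kU_k=U_{k-1}+O(1/q_k)$. The operators $A_k$ are uniformly bounded, and $q_k$ grows doubly exponentially. So the limits $V_k=\lim_{j\to\infty}A_{k+1}\cdots A_jU_j$ exist, and
\begin{equation}\label{limit}
V_k=U_k+O(1/q_k),\qquad V_0=G_kV_k\qquad(k\ge1).
\end{equation}
We define $\zeta\in\R^s$ as the image of $V_0$ under the change of variables
\begin{equation}\label{change}
x=z+z',\qquad x'=\sqrt2\,(z-z').
\end{equation}

By means of~\eqref{change}, we regard an integer polynomial $R$ in $(x,x')$ as a polynomial in $(z,z')$ over $\OO$. It is then \emph{symmetric}, in the sense that $\bar R(z,z')=R(z',z)$. This property is preserved by $R\mapsto R\circ A$. Put
\[
\|R\|_k=\|R\circ G_k\|.
\]

Let $\ell=\ell(H)$ be least with $q_\ell\ge H^{2d(N'+2)}$. Let $R\ne0$ have degree at most $d$. By~\eqref{density} and Lemma~\ref{remez}, the probability that
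\[
|(R\circ G_\ell)(U_\ell)|\le q_\ell^{-1/2}\|R\|_\ell
\]
is $O(H^{-N'-2})$. There are $O(H^{N'})$ such polynomials of height at most $H$. So, by the Borel--Cantelli lemma and~\eqref{limit}, almost surely all of them satisfy
\begin{equation}\label{generic}
|R(V_0)|\ge q_\ell^{-1}\|R\|_\ell
\end{equation}
when $H$ is large.

Similarly, let $R$ be a fixed integer polynomial of any positive degree. If $R(V_0)=0$, then $|(R\circ G_k)(U_k)|\ll_R\|R\|_k/q_k$ for all $k$. The probability of this inequality tends to $0$ as $k\to\infty$. Thus the coordinates of $\zeta$ are almost surely algebraically independent.

We fix an outcome with both properties. The rest of the proof is deterministic.

\medskip
{\bf A height inequality.} Let $k$ be large, and write $q=q_k$. Put
\begin{align*}
F&=G_{k-JL}\,T_{k-JL+1}\cdots T_{k-J},& S&=T_{k-J+1}\cdots T_k,\\
\Delta&=D_{k-JL+1}\cdots D_{k-J},& D&=D_{k-J+1}\cdots D_k .
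\end{align*}
By (II), $D_j$ commutes with $T_{j'}$ whenever $0<j'-j<JL$. Therefore
\begin{equation}\label{factor}
G_k=FS\Delta D=F\Delta SD,\qquad G_{k-1}=F\Delta S'D',
\end{equation}
where $S'=ST_k^{-1}$ and $D'=DD_k^{-1}$. By (I), the factors of $S$ act on disjoint sets of variables. So $qS$ and $q^{B-1}S^{-1}$ have entries in $\OO$.

Consider the positive integer
\[
h=\prod_{j\le k-J}q_j^{B}\prod_{j\le k-JL}\kappa_j\bar\kappa_j .
\]
The entries of $hF$ and $hF^{-1}$ lie in $\OO$. The entries of $F^{\pm1}$ and their conjugates are bounded by $e^{O(k)}\prod_{j\le k-JL}q_j^{2E}$, and $e^{O(k)}=q^{o(1)}$. By~\eqref{growth}, it follows that $h$, the entries of $hF^{\pm1}$ and their conjugates are all at most $q$ in absolute value.

Call a nonzero polynomial in $(z,z')$ \emph{admissible} if it has degree at most $d$, its coefficients lie in $\OO$, and they and their conjugates are $O(Hq^d)$. From now on, $R$ is a nonzero integer polynomial of degree at most $d$ and height at most $H$. Then
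\[
P=h^d\,R\circ F
\]
is admissible and symmetric.

If $f$ is admissible, the coefficients of $f\circ S$ lie in $q^{-d}\OO$, and they and their conjugates are $O(Hq^d)$. Taking norms, we see that every nonzero coefficient $a$ of $f\circ S$ satisfies
\begin{equation}\label{liouville}
H^{-1}q^{-3d}\ll|a|\ll Hq^d .
\end{equation}

A \emph{head variable of level $j$}, where $k-J<j\le k$, is a variable $y=z_i$ or $y=z_i'$ with $i$ a $j$-head. Put $q(y)=q_j$. Put $\delta(y)=\delta_j$ if $y=z_i$, and $\delta(y)=\bar\delta_j$ if $y=z_i'$. Extend $q(\cdot)$ and $\delta(\cdot)$ multiplicatively to monomials $\mu$ in the head variables. Write
\[
f\circ S=\sum_\mu c_\mu\,\mu,
\]
where the $c_\mu$ are polynomials in the other variables. We say that $\mu$ \emph{occurs} in $f$ if $c_\mu\ne0$. It is \emph{minimal} if it occurs and no proper divisor of it does.

\begin{lemma}\label{height}
If $f$ is admissible and $\mu$ is minimal for $f$, then $q(\mu)^{B-2}\ll Hq^{2d}$.
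\end{lemma}

\begin{proof}
For a head variable $y=z_{i_0}$, let $\partial_y^*$ be the derivative with respect to the last variable $z_{i_{B-1}}$ of its block. For $y=z'_{i_0}$ use $z'_{i_{B-1}}$. By~\eqref{inverse} and the chain rule,
\[
(\partial_y^*f)\circ S=\Bigl(\lambda_y\frac{\partial}{\partial y}+Y_y\Bigr)(f\circ S).
\]
Here $Y_y$ is a combination, with constant coefficients, of derivatives in variables that are not head variables. The number $\lambda_y$ is nonzero, and $|\lambda_y|,|\bar\lambda_y|\ll q(y)^{2-B}$.

Let $\mu=\prod y^{e_y}$. Apply $\prod(\partial_y^*)^{e_y}$ to $f$, compose with $S$, and set all head variables equal to zero. The result has coefficients in $q^{-d}\OO$. Since $\mu$ is minimal, it equals
\[
c_\mu\prod_y e_y!\,\lambda_y^{e_y}.
\]
This polynomial is nonzero, and its coefficients and their conjugates are $O(Hq^dq(\mu)^{2-B})$. But a nonzero $a\in q^{-d}\OO$ has $\max(|a|,|\bar a|)\ge q^{-d}$. The lemma follows.
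\end{proof}

\medskip
{\bf Removing the levels that are large compared with $H$.} We claim that for large $H$,
\begin{equation}\label{descent}
q_k^{B'}>H\quad\Longrightarrow\quad\|R\|_k\ge q_k^{-2B}\|R\|_{k-1}.
\end{equation}

Split $P$ into its components that are homogeneous in the variables $z$ of each $j$-block, and also in the variables $z'$ of each $j$-block, for $k-J<j\le k$. These components are admissible. The substitutions $S,S',D,D'$ preserve the multidegrees. By (II), the substitution $\Delta$ multiplies each component by a scalar. In view of~\eqref{factor}, it suffices to prove that
\begin{equation}\label{component}
\|f\circ SD\|\ge q^{-2B}\|f\circ S'D'\|
\end{equation}
for each nonzero component $f$.

Let $\mu$ be minimal for $f$. Lemma~\ref{height} gives $q(\mu)^{B-2}\ll q^{B-3}$, so $q(\mu)<q$. Thus $\mu$ contains no variable of level $k$, and $\mu\circ T_k^{-1}=\mu$. The polynomial $f\circ S$ lies in the ideal generated by the minimal monomials. Hence so does $f\circ S'=(f\circ S)\circ T_k^{-1}$.

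Let $v$ be the largest value of $\delta(\mu)$ over the minimal $\mu$. Every monomial of $f\circ S'$ is divisible by a minimal one, and therefore
\[
\|f\circ S'D'\|\ll Hq^d\,v .
\]
On the other hand, \eqref{liouville} gives $\|f\circ SD\|\gg H^{-1}q^{-3d}v$. Since $H^2q^{4d}<q^{2B-6}$, we obtain~\eqref{component}, and hence~\eqref{descent}.

\medskip
{\bf Proof of (a).} Now let $k$ be the largest index with $q_k^{B'}\le H$. Then $k<\ell$, and $k\to\infty$ as $H\to\infty$. Apply~\eqref{generic}, and then~\eqref{descent} at the indices $\ell,\ell-1,\dots,k+1$. Using~\eqref{growth}, the bound $q_\ell\le H^{3d(N'+2)}$ and~\eqref{eps}, we find that
\[
|R(V_0)|\ge q_\ell^{-25B}\|R\|_k\ge H^{-0.01M}\|R\|_k .
\]

Let $v$ now be the largest value of $\delta(\mu)$ over the $\mu$ occurring in $P$. By~\eqref{growth}, the diagonal entries of $\Delta$ and $\bar\Delta$ are $\gg q^{-2E/B^3}$. Since $h^dR\circ G_k=P\circ S\Delta D$, it follows from~\eqref{liouville} that
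\[
\|R\|_k\gg H^{-1}q^{-4d}q^{-2dE/B^3}v\ge H^{-2-0.01M}v .
\]
Consequently
\begin{equation}\label{value}
|R(V_0)|\gg H^{-2-0.02M}v .
\end{equation}

It remains to bound the gradient. Put $W=\Delta DV_k$, so that $V_0=FSW$. All coordinates of $W$ are $O(1)$, and the coordinate belonging to a head variable $y$ is $O(\delta(y))$. Every monomial of $P\circ S$ is divisible by a minimal one. By the chain rule and~\eqref{liouville},
\begin{equation}\label{chain}
|\nabla R(V_0)|\ll q\,|\nabla(P\circ S)(W)|\ll Hq^{d+1}\Bigl(v+\sum_{\mu}\sum_{y\mid\mu}\delta(\mu/y)\Bigr),
\end{equation}
where $\mu$ runs through the minimal monomials for $P$.

Write such a monomial as $\mu=\mu_1(z)\mu_2(z')$, and put $X=q(\mu_1)$ and $Y=q(\mu_2)$. Since $P\circ S$ is symmetric, the monomial $\mu_2(z)\mu_1(z')$ also occurs in $P$. Hence
\[
X^{-2E}Y^{-E}\ll v\qquad\text{and}\qquad X^{-E}Y^{-2E}\ll v .
\]
If $y\mid\mu_1$, the second inequality gives $\delta(\mu/y)\ll Y^{-E}\ll(XY)^Ev$. If $y\mid\mu_2$, the first gives $\delta(\mu/y)\ll X^{-2E}\ll Y^Ev$. Moreover, by Lemma~\ref{height} and $q\le H^{1/B'}$,
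\[
XY=q(\mu)\ll(Hq^{2d})^{1/(B-2)}\le H^{1/B'}.
\]
So~\eqref{chain} yields
\[
|\nabla R(V_0)|\ll H^{2+E/B'}v\le H^{2+0.83M}v .
\]
Comparing this with~\eqref{value}, we get $|\nabla R(V_0)|\ll H^{4+0.85M}|R(V_0)|$. The change of variables~\eqref{change} alters the size of the gradient by a bounded factor. Since $M$ is large, (a) follows.

\medskip
{\bf Proof of (b).} We have $\log q_{k+1}/\log q_k\to1.1<0.98/0.88$. So for large $H$ there is a $k$ such that $q=q_k$ satisfies
\[
H^{0.88}\le q^{2B}\le H^{0.98}.
\]
We use $F$, $S$, $h$ and $W$ for this $k$. For a $k$-head $i$, let $\Lambda_i(z)$ be the $i$th coordinate of $q^{B-1}hS^{-1}F^{-1}z$. These $m$ linear forms are linearly independent. Their coefficients lie in $\OO$ and, together with their conjugates, are $O(q^B)$. Since $S^{-1}F^{-1}V_0=W$, at the point $(z,z')=V_0$ we have
\[
|\Lambda_i(z)|\ll q^{B-2E},\qquad|\bar\Lambda_i(z')|\ll q^{B-E}.
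\]

By~\eqref{change}, $4z=2x+\sqrt2x'$ and $4z'=2x-\sqrt2x'$. So $4\Lambda_i(z)$ and $4\bar\Lambda_i(z')$ are conjugate linear forms in $(x,x')$ over $\OO$. Hence, for each unordered pair of $k$-heads $i,j$, possibly equal,
\[
Q_{ij}=16\bigl(\Lambda_i(z)\bar\Lambda_j(z')+\Lambda_j(z)\bar\Lambda_i(z')\bigr)
\]
is an integer quadratic form in $(x,x')$. These forms are linearly independent, because the $2m$ linear forms $\Lambda_i(z)$, $\bar\Lambda_i(z')$ are. They satisfy
\[
H(Q_{ij})\ll q^{2B}\le H^{0.98},\qquad
|Q_{ij}(\zeta)|\ll q^{2B-3E}\le H^{1-1.056M}\le H^{-1.04M}.
\]
Their number is $m(m+1)/2\ge bn^2$, where $b=\varepsilon^2/(32J^2B^2)$ depends only on $d$. This proves Lemma~\ref{key}.

\end{document}
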